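\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Lens rigidity for non-trapping surfaces with conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth compact non-trapping surface with strictly convex boundary is lens rigid, whether or not it has conjugate points, and that local boundary rigidity holds in dimension two. For a non-convex boundary, conjugate points need only be excluded from a subset that we call the core. Some such condition is necessary: we construct two non-trapping metrics on the disk that have the same lens data and are not related by an isometry fixing the boundary.
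\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian surface with boundary. All surfaces are smooth and connected, and they need not be orientable. The geodesic issued from $y\in\pl SM$ stays in $M$ for a maximal time $\tau_g(y)\in[0,\infty]$ and, if this time is finite, it leaves with a velocity $\sigma_g(y)\in\pl SM$. The pair $(\tau_g,\sigma_g)$ is the \emph{lens data}. The surface is \emph{non-trapping} if no geodesic stays in it for an infinite time.

To compare two surfaces, we fix an isometry between their boundaries and identify their collars by boundary normal coordinates. It then makes sense to say that they have the same lens data, or that their metrics agree to infinite order at the boundary. We call $(M,g)$ \emph{lens rigid} if every compact surface with the same lens data is isometric to it by a map fixing the boundary.

A conjecture of Uhlmann, recorded in \cite[Section 1]{SU} for boundaries that need not be convex, predicts that all non-trapping manifolds are lens rigid. Guillarmou, Mazzucchelli and Tzou \cite[Theorem 3]{GMT} proved uniqueness within the class of oriented non-trapping surfaces without conjugate points. Here we allow conjugate points.

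A compact set $S\subset M$ is called \emph{concave} if no smooth function with positive definite Hessian, defined near a point of $S$, attains a local maximum on $S$ at that point. The \emph{core} of $(M,g)$ is the union of its concave subsets. Our main result is the following.

\begin{thm}\label{th1}
Let $(M_1,g_1)$ be a non-trapping compact surface such that no geodesic segment contained in its core has conjugate endpoints. Let $(M_2,g_2)$ be any compact surface that has the same lens data and agrees with it to infinite order at the boundary. Then there is an isometry $M_1\to M_2$ that fixes the boundary.
\end{thm}

If neither surface has conjugate points, the agreement at the boundary follows from the lens data \cite{SU}. Thus Theorem~\ref{th1} contains \cite[Theorem 3]{GMT}. By \cite[Theorem 7]{GMT}, it then also contains the boundary rigidity theorem \cite[Theorem 1]{GMT}. At the other extreme, we will see that a non-trapping surface with strictly convex boundary has empty core, and hence so do all its subdomains. This settles the conjecture for surfaces with strictly convex boundary.

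\begin{thm}\label{th2}
Every non-trapping compact surface with strictly convex boundary is lens rigid.
\end{thm}

The proof is local, and it gives a result with partial data as well.

\begin{thm}\label{th3}
Let $g_1,g_2$ be metrics on a surface $M$ whose boundary is strictly convex at $p\in\pl M$ for both of them. Assume that their boundary distance functions agree near $(p,p)$. Then $\psi^*g_2=g_1$ near $p$, for a local diffeomorphism $\psi$ that fixes the boundary pointwise.
\end{thm}

Our last theorem shows that the condition on the core cannot be dropped. In particular, the conjecture is false without convexity.

\begin{thm}\label{th4}
The closed disk carries two non-trapping metrics with strictly concave boundary that coincide near the boundary and have the same lens data, but are not related by any isometry fixing the boundary.
\end{thm}

Let us compare these statements with earlier work. Simple surfaces are rigid by the theorem of Pestov and Uhlmann \cite{PU}. In dimension $n\geq3$, Stefanov, Uhlmann and Vasy \cite{SUV} proved the analogue of Theorem~\ref{th3}, and lens rigidity under a convex foliation condition. Their method rests on an ellipticity that fails for $n=2$. In dimension two, conjugate points had been allowed under other kinds of hypotheses, such as rotational symmetry, analyticity \cite{Va}, or closeness to a generic metric with sufficiently many geodesics free of conjugate points \cite{SU}. Even for the linearized local problem, the results we know for general surfaces require analyticity; see the survey \cite{JR}. The previous counterexamples to lens rigidity that we know, such as those of \cite{CK}, have trapped geodesics. We do not treat trapped geodesics here; see \cite{Gui} for the hyperbolic case. We also leave open whether the agreement at the boundary in Theorem~\ref{th1} is always automatic.

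The main difficulty is that conjugate points can cancel the singularities of the X-ray transform on a surface \cite{MSU}, so that stability estimates are not available. We replace them by a unique continuation principle modelled on Holmgren's theorem, as used in \cite{BQ}. The analytic structure it needs is present for every smooth metric: it is the complex structure of the transport twistor space of Bohr and Paternain \cite{BP}, whose projective version underlies the work of LeBrun and Mason \cite{LM}. Our charts on this space are variants of the blow-down maps of Bohr, Monard and Paternain \cite{BMP1}. The idea of transferring holomorphic first integrals from one metric to the other comes from \cite{PU}, and that of recovering an isometry from a holomorphic map of twistor spaces from \cite{BMP2}. Theorem~\ref{th4} exploits the cancellation of singularities through the Nash--Moser theorem, in the spirit of Guillemin's construction of Zoll metrics \cite{Gu}.

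\section{Geometric and complex preliminaries}

\subsection{The twistor space}
Let $(N,g)$ be an oriented surface. On $SN$ we have the Liouville form $\alpha$, the geodesic vector field $X$ with flow $\varphi_t$, the vertical field $V$, the field $X_\perp=[X,V]$, and the flip $\iota(x,v)=(x,-v)$. Functions are called even or odd with respect to $\iota$. We expand them as $w=\sum w_k$ with $Vw_k=ikw_k$, and we write $X=\eta_++\eta_-$, where $\eta_\pm$ shifts the degree $k$ by $\pm1$. Symbols such as $w_{\geq0}$ denote partial sums. A \emph{first integral} is a smooth solution of $Xw=0$. A function is \emph{fiberwise holomorphic} if $w_{<0}=0$.

The twistor space $Z$ is the closed unit disk bundle of $N$, with fibers $Z_x$, and we put $Z^\circ=Z\setminus SN$. If $g=e^{2\lambda}|dz|^2$, write its points as $(z,e^{-\lambda}\mu)$ with $|\mu|\leq1$. The commuting vector fields
\[
\Xi=\pl_{\bar z}+\mu^2\pl_z+(\lambda_{\bar z}-\mu^2\lambda_z)\mu\pl_\mu,\qquad \pl_{\bar\mu}
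\]
span the antiholomorphic tangent bundle of a complex structure on $Z^\circ$, for which the fibers are complex curves \cite{BP,BMP1}. On functions that are holomorphic in $\mu$, we have $\Xi=\mu e^\lambda X$ along $SN$. Hence a fiberwise holomorphic first integral $w$ extends to a smooth function on $Z$ that is holomorphic in $Z^\circ$, and $w_0$ is holomorphic on $N$.

We say that a first integral is \emph{holomorphic at} $y\in SN$ if it has a continuous extension to a neighborhood of $y$ in $Z$ that is holomorphic off $SN$.

\subsection{First integrals near a geodesic}
Let $\gamma:[a,b]\to N$ be a geodesic without conjugate points. After pulling back the metric by Fermi coordinates, we may regard $\gamma$ as embedded in an oriented strip. Let $D$ be a thin closed disk containing $\gamma$ in its interior. As $D$ shrinks to $\gamma$, its geodesics subconverge to subsegments of $\gamma$. So we may assume that $D$ is non-trapping and has no conjugate points. We may also assume that the branch of $\exp_x^{-1}q$ determined by $\gamma$ is smooth on $D\times D$. Fix a global isothermal coordinate $z$ on $D$, and set
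\[ r_q(x,v)=g(\exp_x^{-1}q,v^\perp).\]
Let $\mc A(D)$ be the Fr\'echet space of even, fiberwise holomorphic first integrals on $SD$. The next lemma uses the holomorphic integrating factors of \cite{SaU,PSU}.

\begin{lem}\label{l:integrals}
There is $w\in\mc A(D)$ with $w_0=z$. Moreover, for every $q\in D^\circ$ there is $k_q\in C^\infty(SD)$ such that $\zeta_q:=\mu e^{k_q}r_q$ belongs to $\mc A(D)$.
\end{lem}

\begin{proof}
By \cite[Proposition 4.4]{GMT}, on a non-trapping surface without conjugate points every smooth function $h$ is the zeroth mode of a first integral $W$. We may take $W$ even, and then $X(W_{\geq0})=\eta_-h$. The choice $h=z$ gives the first claim.

The zero set of $r_q$ consists of the orbits through $S_qD$, and $dr_q\neq0$ on it. Hence $Xr_q/r_q$ is smooth. For $x\neq q$ it is the quotient of a quadratic form in $v$ by a linear factor of that form, so it is linear in $v$; by continuity this also holds at $q$. The function $X\mu/\mu$ is linear in $v$ too. Thus $X(\mu r_q)=(a_1+a_{-1})\mu r_q$, with $a_{\pm1}$ smooth of degree $\pm1$.

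Solve the Cauchy--Riemann equations $\eta_+h=a_1$ and $\eta_-h'=a_{-1}$ on $D$, and choose an even first integral $W$ with $W_0=h'-h$. Then $k_q:=-h-W_{\geq0}$ is even and fiberwise holomorphic, and $Xk_q=-a_1-a_{-1}$. Since $\mu r_q$ only has degrees $0$ and $2$, we get $\zeta_q\in\mc A(D)$.
\end{proof}

\subsection{Wedges}\label{ss:wedges}
Let $G=\{a+i\phi(a)\}\subset\C^2$ be the graph of a smooth map $\phi$, defined near $0\in\R^2$, with $\phi(0)=0$ and $d\phi(0)=0$. The \emph{height} of $\omega\in\C^2$ is
\[ h(\omega)=\Im\omega-\phi(\Re\omega)\in\R^2 .\]
A \emph{wedge} with open convex cone $\Gamma\subset\R^2\setminus\{0\}$ is a set $\{|\Re\omega|<r,\ |h|<r,\ h\in\Gamma\}$. A function on $G$ \emph{extends in the direction} $e$ if, near $0$, it is the continuous boundary value of a holomorphic function on a wedge whose cone contains $e$. We use the edge-of-the-wedge theorem for smooth edges \cite{AH,BCT} in the following form:

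\smallskip
\emph{If a smooth function on $G$ extends in two independent directions $e_1,e_2$, then it extends in every direction $c_1e_1+c_2e_2$ with $c_1,c_2>0$.}
\smallskip

Choose two distinct points $q_1,q_2$ on $\gamma$. They are not conjugate, so $dr_{q_1}$ and $dr_{q_2}$ are independent along $\dot\gamma$. Hence, for suitable constants $n_j\neq0$, the map
\[ \beta=(n_1\zeta_{q_1},n_2\zeta_{q_2}):Z\to\C^2 \]
sends a small transversal to the orbit $\dot\gamma$ diffeomorphically onto a surface $G$ as above. First integrals near $\dot\gamma$ are then the same as smooth functions on $G$.

Put $V_t=V\beta(\dot\gamma(t))\in\R^2$. Its derivative is $X_\perp\beta(\dot\gamma(t))$, which is independent of $V_t$, so $V_t$ turns strictly monotonically. Two of these vectors are parallel only at conjugate points, so the total angle is less than $\pi$.

Write $\mu=e^{i\theta-\delta}$. Then $\beta=\beta|_{\delta=0}+i\delta V\beta+O(\delta^2)$. Therefore $h\circ\beta=\delta\tilde h$, where $\tilde h$ is smooth and $\tilde h(\dot\gamma(t))=V_t$. It follows that
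\begin{equation}\label{e:chart}
(\Re\beta,\ |h\circ\beta|,\ \arg h\circ\beta)
\end{equation}
is a chart of $Z$ at $\dot\gamma(t)$, smooth up to the boundary. Indeed, the three entries detect respectively the directions transverse to the flow, the variable $\delta$, and the direction $X$. So $\beta$ maps small neighborhoods of $\dot\gamma(t)$, with $SN$ removed, biholomorphically onto wedges around $V_t$. Consequently \emph{a first integral is holomorphic at $\dot\gamma(t)$ if and only if it extends in the direction $V_t$}. The edge-of-the-wedge theorem now gives the following.

\begin{prop}\label{p:convex}
Let $\gamma:[a,b]\to N$ be a geodesic without conjugate points, and let $w$ be a first integral near $\dot\gamma([a,b])$. If $w$ is holomorphic at $\dot\gamma(a)$ and $\dot\gamma(b)$, then it is holomorphic at $\dot\gamma(t)$ for all $t\in[a,b]$.\qed
\end{prop}

\section{Holomorphic extension of first integrals}

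\subsection{A tube lemma}
We need a local form of Bochner's tube theorem for a curved edge. Let
\[
\Omega_\eps=\Big\{0<h_1<3\eps,\ -5<\frac{h_2}{h_1}<-\frac12\Big\}\cup\Big\{\frac\eps3<h_1<3\eps,\ \Big|\frac{h_2}{h_1}\Big|<6\Big\}\subset\R^2 .
\]

\begin{lem}\label{l:tube}
Given $r,C>0$, the following holds for all small $\eps>0$. Let $G$ be as in Section~\ref{ss:wedges}, with $|d^2\phi|\leq C$ on $\{|a|<r\}$, and let $\mc T=\{|\Re\omega|<r,\ h(\omega)\in\Omega_\eps\}$. If $w$ is uniformly continuous on $\mc T\cup G$ and holomorphic in $\mc T$, then $w|_G$ extends in the direction $(1,1)$.
\end{lem}

\begin{proof}
Shrink $r$ so that $|d\phi|\leq1/8$. Take $\chi\in C_c^\infty(\{|a|<r\})$ equal to $1$ for $|a|\leq r/2$. Following Baouendi and Treves \cite{BT}, consider the entire functions
\[
w^{(n)}(\omega)=\frac n\pi\int_Ge^{-n(\omega-\omega')^2}\chi(\Re\omega')\,w(\omega')\,d\omega_1'\wedge d\omega_2',\qquad \omega^2:=\omega_1^2+\omega_2^2 .
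\]
We claim that $w^{(n)}\to w$ uniformly on $(\mc T\cup G)\cap\{|\Re\omega|\leq r/8\}$.

For $\omega$ in this set, join $0$ to $h(\omega)$ by a polygonal path $c:[0,1]\to\Omega_\eps\cup\{0\}$ of speed at most $30\eps$. Fix a cutoff $\chi_0$, with values in $[0,1]$, supported in $\{|a|<r/4\}$ and with $\chi_0(0)=1$. Deform $G$ through the graphs
\[
a\mapsto a+i\phi(a)+ic\big(s\chi_0(a-\Re\omega)\big),\qquad s\in[0,1].
\]
The deformation takes place in $\mc T\cup G$ and in the region where $\chi=1$. By Stokes' theorem it does not change the integral. (To apply the theorem, translate the chain by a small positive multiple of $i(1,-1)$ and pass to the limit.) The final graph passes through $\omega$, and for small $\eps$ its Lipschitz constant is at most $1/2$. On it we thus have $\Re(\omega-\omega')^2\geq\frac34|\Re(\omega-\omega')|^2$. The kernel is therefore dominated by a Gaussian approximate identity. Its integral is $1+o(1)$, as one sees by deforming to the plane $\omega+\R^2$. This proves the claim.

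For small $|a|$ and $|\kappa-1|<1/10$, consider the analytic disks
\[
\omega_{a,\kappa}(\tau)=a+i\phi(a)+(I+i\,d\phi(a))\big(\tau,\ \kappa\tau-2i\tau^2/\eps\big),\qquad |\tau-i\eps|\leq\eps .
\]
On the boundary circle, $v:=\Im\tau$ lies in $[0,2\eps]$ and $|\tau|^2=2\eps v$. Taylor's formula gives
\[
h(\omega_{a,\kappa}(\tau))=v\,(1,\ \kappa-4+4v/\eps)+O\big((|a|^2+\eps)v\big),
\]
with a constant depending only on $C$. The slope $\kappa-4+4v/\eps$ lies in $[-3.1,5.1]$, and it is at most $-0.9$ when $v\leq\eps/2$. So for small $\eps$ and $|a|$ the boundaries of the disks lie in the set where $w^{(n)}$ converges uniformly. By the maximum principle, $w^{(n)}$ converges uniformly on the union of the disks.

Taking $\tau=iv$, we see that this union contains the points $a+i\phi(a)+i(I+i\,d\phi(a))b$ with $b=(v,\kappa v+2v^2/\eps)$. These $b$ fill a truncated cone around $(1,1)$. The map from $(a,b)$ to this point is a local diffeomorphism at $0$, and the height of the point is $b+O((|a|+|b|)|b|)$. Hence the union contains a wedge around $(1,1)$, on which $\lim w^{(n)}$ is the required extension.
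\end{proof}

\subsection{A theorem of Holmgren type}

\begin{prop}\label{p:holmgren}
Let $H\subset N$ be a closed domain with smooth boundary, let $p\in\pl H$, and let $v_0\in S_pN$ be tangent to $\pl H$. Let $w$ be a first integral near $S_pN$ that is fiberwise holomorphic over $H$ and holomorphic at $\pm v_0$. Then $w$ is fiberwise holomorphic over a neighborhood of $p$.
\end{prop}

\begin{proof}
We regard $w$ as a function on $Z|_H$ near $Z_p$. Call a point of $Z_p$ \emph{regular} if this function extends to a neighborhood of that point in $Z$, continuously, and holomorphically off $SN$; at points of $S_pN$ we also ask for the boundary value $w$. A vector in $S_pN$ at which $w$ is holomorphic is regular, by boundary uniqueness in each fiber over $H$.

We may use neighborhoods of the form $B\times O$, where $B$ is a small disk around $p$ and $O$ is open in the closed $\mu$-disk. Each component of an overlap of such sets meets $Z|_{H^\circ}$. So the local extensions patch together near any compact set of regular points, and it suffices to prove that all points of $Z_p$ are regular.

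\smallskip
\emph{Step 1: interior points.} This is a case of propagation along complex curves \cite{HT}, and we recall the proof. Near a point of $Z_p\cap Z^\circ$, choose holomorphic coordinates $(\lambda,\zeta)$ with $Z_p=\{\zeta=0\}$. Let $c(s)$ parametrize $\pl H$, with $c(0)=p$. The function $\pl_s\zeta(c(s),\mu)|_{s=0}$ is holomorphic and nowhere zero on $Z_p$. We view it as a function of $\lambda$ and divide $\zeta$ by it. The hypersurface $Z|_{\pl H}$ then has the form $\Im\zeta=O(|\zeta|^2)$. Up to replacing $\zeta$ by $-\zeta$, the set $Z|_{H^\circ}$ contains $\{|\lambda|\leq r,\ |\zeta-i\sigma|\leq\sigma,\ \zeta\neq0\}$ for small $r,\sigma>0$.

Expand $w=\sum c_k(\lambda)(\zeta-i\sigma)^k$. Then $|c_k|\leq C\sigma^{-k}$ for $|\lambda|<r$. If one point $(\lambda_0,0)$ with $|\lambda_0|<r$ is regular, then $|c_k|\leq C\sigma_1^{-k}$ near $\lambda_0$, for some $\sigma_1>\sigma$. By the two-constants theorem, a bound of the same kind holds on each compact subset of $\{|\lambda|<r\}$. So all points $(\lambda,0)$ with $|\lambda|<r$ are regular.

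The set of regular points is therefore open and closed in $Z_p\cap Z^\circ$. It contains the points near $v_0$, hence it is all of $Z_p\cap Z^\circ$.

\smallskip
\emph{Step 2: boundary points.} Let $v\in S_pN\setminus\{\pm v_0\}$ have fiber coordinate $\mu_0$, and let $v_1=\pm v$ point out of $H$. Let $\gamma$ be a short geodesic with $\dot\gamma(0)=v$, and let $x\in\R^2$ be normal coordinates at $p$.

Construct $\beta=(\beta_1,\beta_2)$ as in Section~\ref{ss:wedges}, with $q_2=p$. Then $\beta_2$ vanishes on $Z_p$. We choose $n_1,n_2$ so that $V\beta=(1+O(t),\,t+O(t^2))$ at the point of $\dot\gamma$ over $tv_1$. The rescaled maps
\[
\beta^s(x,\mu)=\big(\beta_1(sx,\mu),\ s^{-1}\beta_2(sx,\mu)\big)
\]
depend smoothly on $s\geq0$, including $s=0$. The same is true of the associated graphs $G^s$ and heights $h^s$. For $s=0$, the map $\beta^0$ is constant along Euclidean geodesics, and $V\beta^0(tv_1,\mu_0)=(1,t)$.

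Write $(h_1,h_2)=h^s\circ\beta^s$. As in \eqref{e:chart}, the map $(\Re\beta^s,h_1,h_2/h_1)$ is a chart near the segment $\{(tv_1,\mu_0):|t|\leq8\}$ for $s=0$, and hence for all small $s$. For some $r>0$ independent of $s$, its image contains the box
\[
|\Re\beta^s|\leq r,\qquad 0\leq h_1\leq r,\qquad |h_2/h_1|\leq7 .
\]
On this box, $1-|\mu|$ is comparable to $h_1$, and $x=(h_2/h_1)v_1+O(r+s)$. Since $v_1$ is transverse to $\pl H$, we can fix $r$ so that, for all small $s$,
\begin{equation}\label{e:inH}
h_2/h_1\leq-1/2\quad\Longrightarrow\quad sx\in H^\circ .
\end{equation}

Next fix $\eps<r/3$ as in Lemma~\ref{l:tube}. It can be chosen independently of $s$, because the graphs $G^s$ converge smoothly. The part of the box where $h_1\geq\eps/3$ has $|\mu|\leq1-c\eps$, and its base points $sx$ tend to $p$ as $s\to0$. For small $s>0$, it therefore lies in the domain of extension given by Step~1.

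Together with \eqref{e:inH}, this shows that $w$ induces, through $\beta^s$, a function that satisfies the hypotheses of Lemma~\ref{l:tube}. So $w$ extends from $G^s$ in the direction $(1,1)$. In other words, $w$ is holomorphic at a point of $\dot\gamma$ lying over $tv_1$, with $t=s+O(s^2)>0$. It is also holomorphic at the points of $\dot\gamma$ over $tv_1$ with $t<0$ small, since these lie over $H^\circ$. By Proposition~\ref{p:convex}, $w$ is holomorphic at $v$.
\end{proof}

\section{Lens and boundary rigidity}

\subsection{Unique continuation of isometries}
A map between open subsets of unit tangent bundles that preserves the Liouville forms is a local diffeomorphism and conjugates the geodesic flows. We call it \emph{isometric} on an open set if it is the differential of a local isometry there.

\begin{prop}\label{p:local}
Let $N,\hat N$ be Riemannian surfaces. Let $H\subset N$ be a closed domain with smooth boundary, and let $\gamma:[a,b]\to N$, with $a<0<b$, be a geodesic tangent to $\pl H$ at $p=\gamma(0)$. Let $\Phi$ be a smooth map from a neighborhood of $S_pN\cup\dot\gamma([a,b])$ to $S\hat N$ that preserves the Liouville forms and commutes with $\iota$ near $S_pN$. Assume that:
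\begin{itemize}
\item[(i)] $\Phi$ is isometric over the points of $H^\circ$ near $p$, and near $\dot\gamma(a)$ and $\dot\gamma(b)$;
\item[(ii)] neither $\gamma$ nor its image geodesic $\hat\gamma$ has conjugate points.
\end{itemize}
Then $\Phi$ is isometric over a neighborhood of $p$.
\end{prop}

\begin{proof}
By continuity, $\Phi$ maps $S_pN$ isometrically onto a fiber $S_{\hat p}\hat N$. Compose $\Phi$ with a local section of $SN$ and with the base projection. We obtain a smooth map $\psi$ near $p$ that is isometric on $H^\circ$, and is therefore a local diffeomorphism at $p$. Thus $\hat H=\psi(H)$ is, near $\hat p$, a smooth domain whose boundary is tangent to $\hat\gamma$.

We pass to thin disks $D,\hat D$ around $\gamma,\hat\gamma$, oriented so that $d\Phi(V)=V$ at $\dot\gamma(a)$. Use the flow to transport the vectors $V$ and $d\Phi^{-1}(V)$ along $\dot\gamma$ to a single contact plane. They start from the same vector, and they turn in the same sense, which is dictated by $d\alpha$. By (ii) each turns by less than $\pi$. They are parallel at $t=0$ and at $t=b$, so they point in the same direction there. Hence all the isometries in (i) preserve the orientation.

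For $w\in\mc A(D)$, put $\hat w=w\circ\Phi^{-1}$. This first integral is holomorphic at both ends of the lift of $\hat\gamma$. By Proposition~\ref{p:convex} and evenness, it is holomorphic at both unit vectors tangent to $\pl\hat H$ at $\hat p$. It is also fiberwise holomorphic over $\hat H$. By Proposition~\ref{p:holmgren}, $\hat w$ is fiberwise holomorphic over a disk of some radius $1/n$ around $\hat p$. For fixed $n$, this condition defines a closed subspace of $\mc A(D)$. By Baire's theorem, a single disk $B$ works for all $w$.

Choose $W\in\mc A(D)$ with $W_0=z$. After shrinking $B$, the formula $z\circ\Psi=\hat W_0$ defines a holomorphic map $\Psi:B\to D^\circ$, equal to $\psi^{-1}$ on $\hat H\cap B$. For every $w\in\mc A(D)$ we have
\begin{equation}\label{e:centers}
\hat w_0=w_0\circ\Psi\quad\text{on }B,
\end{equation}
because both sides are holomorphic and they agree on $\hat H\cap B$.

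Fix $\hat x\in B$, put $x=\Psi(\hat x)$, and let $F$ be the restriction of $\hat\zeta_x$ to the circle $S_{\hat x}\hat D$. The function $\zeta_x$ vanishes on $Z_x$, so $F_0=0$ by \eqref{e:centers}. Being even and holomorphic, $F$ is divisible by $\mu^2$.

On the other hand, Lemma~\ref{l:integrals} writes $F$ as the product of the real function $\rho=r_x\circ\Phi^{-1}$ and a nowhere zero function. The latter has winding number one, because $\Phi^{-1}(S_{\hat x}\hat D)$ is homotopic to the oriented fiber $S_pD$. Thus $F=\rho\,\mu e^{k}$ for a smooth function $k$ on the circle. Choose $m$ holomorphic in the $\mu$-disk with $\Im m=\Im k$ on the circle. Then $\mu^{-1}e^{-m}F$ is holomorphic, real on the circle, and zero at the origin. So it vanishes identically, and $\rho\equiv0$.

This means that $\Phi^{-1}(\hat x,\hat v)=\varphi_{t(\hat v)}(x,v(\hat v))$, where $t$ and $v$ are smooth and $t$ is small. The Liouville form vanishes along this curve, which gives $dt=0$. Since $\Phi$ commutes with $\iota$, we also have $t(-\hat v)=-t(\hat v)$. Hence $t=0$, and $\Phi^{-1}$ covers $\Psi$. Projecting the identity $d\Phi^{-1}(X)=X$ to the base gives $\Phi^{-1}=d\Psi$. In particular $\Psi$ is a local isometry.
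\end{proof}

\subsection{Local rigidity: proof of Theorem \ref{th3}}
By \cite{LSU}, after a change of coordinates fixing the boundary, $g_1$ and $g_2$ agree to infinite order along $\pl M$ near $p$. We extend both by the same metric outside $M$. The boundary distance near $(p,p)$ determines the lens data of all short chords near $p$; see \cite[Section 1]{SUV}.

Near $p$, the surface $M$ has a defining function, positive in $M^\circ$, that is strictly concave along the geodesics of both metrics. So a short geodesic near $p$ meets $M$ in an interval. Fix a small $T>0$, and consider the $g_1$-unit vectors $y$, based in a much smaller disk around $p$, such that $\varphi^1_{T}y$ or $\varphi^1_{-T}y$ lies outside $M$. They form an open set that contains $S_pM$ and all the vectors based outside $M$. On it we define
\[\Phi(y)=\varphi^2_{\mp T}\varphi^1_{\pm T}y\qquad\text{if }\varphi^1_{\pm T}y\text{ lies outside }M.\]
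When both signs are allowed, the two values agree, by the equality of the lens data of short chords. The map $\Phi$ preserves the Liouville forms, commutes with $\iota$, and is the identity outside $M$.

Apply Proposition~\ref{p:local} to the exterior of $M$ and a very short geodesic tangent to $\pl M$ at $p$. We get $\Phi=d\psi$ near $p$, where $\psi$ is an isometry. It is the identity outside $M$, hence also on $\pl M$. \qed

\subsection{Global rigidity: proof of Theorem \ref{th1}}
Extend $(M_1,g_1)$ to a closed surface $N_1=M_1\cup E$, where $\pl E=\pl M_1$. Glue the same Riemannian surface $E$ to $M_2$ to obtain $N_2$. The metric of $N_2$ is smooth, by the agreement at the boundary.

Suppose that $y$ lies over $E^\circ$, and that $\varphi^i_ty$ lies over $E^\circ$ for one of the indices $i=1,2$. Then $\varphi^1_ty=\varphi^2_ty$. Indeed, this follows from the lens data when the $g_i$-geodesic only meets $\pl E$ transversally. By Sard's theorem such $y$ are dense, and the general case follows by continuity. Since every orbit in $SN_1$ meets $SE^\circ$, the formula
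\[\Phi(\varphi^1_ty)=\varphi^2_ty,\qquad y\in SE^\circ,\ t\in\R,\]
defines a smooth injective map $\Phi:SN_1\to SN_2$. It preserves the Liouville forms and commutes with $\iota$. Let $U\supset E^\circ$ be the open set of points over a neighborhood of which $\Phi$ is isometric.

\begin{lem}\label{l:maslov}
Let $\gamma$ be a geodesic segment in $N_1$ with endpoints in $U$. If $\gamma$ has no conjugate points, then neither does its image under $\Phi$.
\end{lem}

\begin{proof}
The contact planes of $SN_1$ contain two line fields: the vertical one $L_1$, and the pull-back $L_2$ of the vertical one by $\Phi$. Let $\vartheta:SN_1\to\R/\pi\Z$ be the angle from $L_1$ to $L_2$, measured with the Sasaki metric and the orientation given by $d\alpha$. Then $\vartheta=0$ over $U$. Also $\vartheta\circ\iota=-\vartheta$, since $\iota$ preserves the metric and both line fields but reverses $d\alpha$.

Because $N_1$ is connected, $\vartheta$ is null-homotopic on every fiber, so it has a real lift $\tilde\vartheta$ on each fiber. The sum $\tilde\vartheta+\tilde\vartheta\circ\iota$ is a constant in $\pi\Z$. Its class modulo $2\pi$ does not depend on the lift and is locally constant on $N_1$, so it is zero. Thus each fiber carries a unique odd lift. These lifts form a continuous function on $SN_1$ that vanishes over $U$.

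Now transport $L_1$ and $L_2$ along $\dot\gamma$ to a single contact plane. We obtain two paths in a projective line that turn strictly monotonically in the same sense. The real lift of $\vartheta$ provides a homotopy between them with fixed endpoints, so they turn by the same total amount. In each metric, the absence of conjugate points means precisely that the path makes less than a full turn.
\end{proof}

Put $S=N_1\setminus U\subset M_1$. We first show that $S$ is concave. Suppose that a function $\rho$ with positive definite Hessian has a local maximum on $S$ at $p$. If $d\rho(p)\neq0$, let $H=\{\rho\geq\rho(p)\}$. If $d\rho(p)=0$, then $p$ is isolated in $S$, and we let $H$ be any smooth domain with $p$ on its boundary. In both cases $H^\circ\subset U$ near $p$, and a short geodesic tangent to $\pl H$ at $p$ has its endpoints in $U$. Lemma~\ref{l:maslov} and Proposition~\ref{p:local} give $p\in U$, a contradiction. Hence $S$ is concave, and it lies in the core.

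Suppose now that $S\neq\varnothing$. Choose a small closed geodesic disk $H$ with $H^\circ\subset U$ that touches $S$ at a point $p$. Let $\gamma$ be the geodesic tangent to $\pl H$ at $p=\gamma(0)$, and let $I\ni0$ be the maximal interval such that $\gamma(I)\subset S$. It is compact because $M_1$ is non-trapping, and $\gamma|_I$ has no conjugate points because $S$ lies in the core. By the maximality of $I$, there is a slightly larger interval $[a,b]$, containing $I$ in its interior and still free of conjugate points, with $\gamma(a),\gamma(b)\in U$. Lemma~\ref{l:maslov} and Proposition~\ref{p:local} give again the contradiction $p\in U$.

Therefore $U=N_1$, and $\Phi=d\psi$ for an injective local isometry $\psi:N_1\to N_2$. Its image is open and closed, so $\psi$ is an isometry. It is the identity on $E$, and hence it maps $M_1$ onto $M_2$ fixing the boundary. \qed

\subsection{Convex boundary: proof of Theorem \ref{th2}}
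Let $(M_1,g_1)$ be non-trapping with strictly convex boundary, and let $(M_2,g_2)$ have the same lens data. A chord that enters at a small angle $\theta$ has length $\tau=O(\theta)$. In $M_2$, Taylor's formula for the distance to the boundary gives $\sin\theta=\frac12\kappa\tau\cos^2\theta+O(\tau^2)$, where $\kappa$ is the geodesic curvature of $\pl M_2$. So $\kappa>0$. Both boundaries being strictly convex, the lens data determine the jets of the metrics at the boundary \cite{LSU}, \cite[Section 3]{SU}. By Theorem~\ref{th1}, it remains to show that the core of $M_1$ is empty.

For this we use the curve shortening flow, as in \cite{BGL}. Evolve a component of $\pl M_1$. By the maximum principle, the curves stay strictly convex, move strictly inward, and remain in $M_1$. By Grayson's theorem \cite{Gr}, they either shrink to a point in finite time or subconverge to a closed geodesic. The second case is excluded by non-trapping. So they shrink to a point $o$ and sweep out a disk, which must be all of $M_1$.

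The arrival time $T$ is continuous on $M_1$, and it has its strict maximum at $o$. Away from $o$ it is smooth, without critical points, and its level curves are strictly convex. Let $S\neq\varnothing$ be compact, and let $p$ minimize $T$ on $S$. If $p=o$, then $S=\{o\}$, which is not concave. Otherwise $e^{-AT}$ has positive definite Hessian near $p$ for large $A$, and it attains its maximum on $S$ at $p$. So $S$ is not concave in this case either. \qed

\section{Non-trapping surfaces that are not lens rigid}

\subsection{The background metric}
On the unit sphere $N\subset\R^3$, with round metric $g_{\rm rd}$, set
\[
g_0=e^{2\eps x_1x_3}g_{\rm rd},\qquad M=\{x_3\leq\delta\},\qquad K=\{x_3\geq\delta\}.
\]
We first fix $\delta>0$ small, and then $\eps>0$ small compared to $\delta$. The function $x_3$ is then strictly concave along the $g_0$-geodesics in $\{x_3\geq\delta/8\}$. In particular $\pl M$ is strictly concave. Moreover
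\[
\Sigma=\{(x,v)\in SN:\ x\in K,\ dx_3(v)=0\}
\]
is a compact $\iota$-invariant surface with boundary, transverse to the flow. Every vector over $K$ is joined to $\Sigma$ by an orbit that stays over $K$.

\begin{lem}\label{l:background}
The surface $(M,g_0)$ is non-trapping. Every $y\in SN\setminus\Sigma$ lies on a compact orbit segment that avoids $\Sigma$ and contains a subsegment over $\{x_3<\delta/2\}$ with a pair of conjugate points in its interior.
\end{lem}

\begin{proof}
Parametrize a geodesic $x(t)$ by round arclength, and put $L=x\times\dot x$. The geodesic equation gives
\[\dot L=-\eps\,(x_3L_1+x_1L_3)\,\dot x .\]
On time intervals of bounded length, $x(t)$ is $O(\eps)$-close to a great circle. If it stays in $M$ for all $t\geq0$, these great circles are $O(\delta)$-close to the equator. Then $L=\pm e_3+O(\delta)$ and $\dot x=\pm(-x_2,x_1,0)+O(\delta)$, so that $\dot L_2=-\eps(x_1^2+O(\delta))$. Thus $L_2$ decreases by at least $\eps$ in each period $2\pi$. This is impossible since $|L|=1$.

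For the second claim, let $x(t)$ be the geodesic through $y$ at $t=0$. For $|t|\leq4\pi$, the function $x_3(t)$ is $O(\eps)$-close in $C^2$ to $-A\cos(t-t_0)$, for some $A\in[0,1]$ and $|t_0|\leq\pi$. The interval of length $\pi+\delta/2$ centered at $t_0$ lies over $\{x_3<\delta/2\}$. It has conjugate points in its interior, because the curvature is $1+O(\eps)$.

If $A\leq\delta/2$, the orbit does not meet $\Sigma$ for $|t|\leq4\pi$. Otherwise it can only meet $\Sigma$ at the nondegenerate maxima of $x_3$, which lie near $t_0+\pi+2\pi\Z$. Of the two maxima surrounding $t=0$, neither separates it from the interval of the above kind that lies between them. If $t=0$ is itself a maximum, it is not a point of $\Sigma$ by assumption. This gives the required segment.
\end{proof}

\subsection{The linearized problem}
From now on, $f\in C^\infty(N)$ is real, small, and supported in $\{x_3\leq3\delta/4\}$. We identify the unit tangent bundle of $e^{2f}g_0$ with $SN$ by rescaling. Its Liouville form is then $\alpha_f=e^f\alpha_0$, and we denote its geodesic vector field by $X_f$. The fiberwise Fourier decomposition does not depend on $f$.

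We write $\|\cdot\|_n$ for $C^n$ norms, and we use the tame calculus of Hamilton \cite{Ha}. Products, compositions, inverses of diffeomorphisms, flows and integrals are smooth tame operations. The Fourier multipliers and fiberwise projections below are tame linear maps. The letter $d$ denotes constants independent of $n$.

\begin{lem}\label{l:linear}
For $f$ near $0$, there is a smooth tame family of linear maps $h\mapsto(u_fh,F_fh,R_fh)$, defined on real even functions $h\in C^\infty(SN)$, such that
\begin{equation}\label{e:linear}
X_f(u_fh)+F_fh=h-R_fh .
\end{equation}
Here $u_fh$ is odd and vanishes on $\Sigma$, $F_fh$ is a function on $N$, and $R_fh$ is even. All three are real, and the last two are supported over $\{x_3\leq\delta/2\}$. Moreover
\begin{equation}\label{e:gain}
\|R_fh\|_{n+1}\leq C_n\big(\|h\|_n+\|f\|_{n+d}\|h\|_0\big),\qquad n\geq0 .
\end{equation}
\end{lem}

\begin{proof}
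It is enough to obtain \eqref{e:linear} with complex-valued terms of arbitrary parity, up to an odd error. We then take the real and even part of the identity. We call $X_fu$ \emph{admissible} if $u|_\Sigma=0$.

\smallskip
\emph{Step 1: reduction to transversals.} Enlarge $\Sigma$ slightly, and take a thin flow box around it, contained in the region $\{x_3>3\delta/4\}$. Let $\chi_0$ be supported in this box and equal to $1$ near $\Sigma$. Subtracting the admissible term $X_f(\chi_0\int_0^th)$ makes $h$ vanish on a fixed neighborhood of $\Sigma$, with no loss of derivatives. By a fixed finite partition of unity, we may then assume that $h$ is supported in a small neighborhood of a point $y\notin\Sigma$.

Let $B\subset\R^2$ parametrize a small transversal through $y$. Let $I$ be the time interval of the segment in Lemma~\ref{l:background}, slightly enlarged, and let $I'\subset I$ correspond to its subsegment. For small $B$ and $f$, the flow of $X_f$ defines a local diffeomorphism $B\times I\to SN\setminus\Sigma$ that maps $B\times I'$ over $\{x_3<\delta/2\}$. We push compactly supported functions forward by this map, summing over the preimages. This operation sends $\pl_t$ to $X_f$. Hence, up to an admissible term, $h$ can be replaced by the push-forward of any function in $C_c^\infty(B\times I)$ that has the same integral in $t$. Call this integral $a\in C_c^\infty(B)$. It is supported in a fixed compact set, and
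\[\|a\|_n\leq C_n(\|h\|_n+\|f\|_{n+d}\|h\|_0).\]

\smallskip
\emph{Step 2: use of the conjugate points.} For $f=0$, let $Y_t\in T_yB$ be the vector obtained by transporting $V$ from $\varphi_ty$ back to $y$ and projecting along the flow. It turns by more than $\pi$ as $t$ runs through $I'$. So for every covector $\xi\neq0$ there are times $t_\pm\in I'$ with $\pm\xi(Y_{t_\pm})>0$.

By compactness there is a finite partition of unity $1=\sum\psi_j(\xi)$, smooth and homogeneous for $|\xi|\geq1$, such that one pair $t_\pm$ works on each cone $\operatorname{supp}\psi_j\cap\{|\xi|\geq1\}$. Taking $B$ and $f$ small, we can ensure that the inequalities $\pm\xi(Y_t)\geq c|\xi|$ persist at all points of $B$, for $t$ near $t_\pm$. Choose $\chi_B\in C_c^\infty(B)$ equal to $1$ on the support of $a$. Then $a$ is the sum of the functions $b=\chi_B\,\psi_j(D)a$, and we treat each of them separately.

Let $\kappa_\pm(t)$ be bump functions of integral $1$ concentrated near $t_\pm$. Let $\kappa\in C_c^\infty(I')$ satisfy $\kappa'=\kappa_+-\kappa_-$. Denote by $w$ and $w^\pm$ the push-forwards of $b\kappa$ and $b\kappa_\pm$, so that $X_fw=w^+-w^-$. By Step~1, $h$ is the sum of the functions $w^+$ and an admissible term. Comparing Fourier modes gives the commutator formula of \cite{PU}, in the form
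\[X_f(w_{>0})=(X_fw)_{>0}+\eta_-w_1-\eta_+w_0.\]
Therefore
\[
w^+=X_f(w_{>0})-\eta_-w_1+\eta_+w_0+\big[(w^+)_{\leq0}+(w^-)_{>0}\big].
\]
All terms are supported over $\{x_3<\delta/2\}$. On the right, the first term is admissible, the second is a function on $N$, and the third is odd. The bracket is our contribution to $R_fh$.

\smallskip
\emph{Step 3: the remainder.} We estimate $(w^+)_{\leq0}$; the other term is symmetric. In coordinates $(x,\theta)$ near the support of $w^+$, we have $w^+=m\cdot(\psi_j(D)a)\circ\Gamma$. Here $\Gamma$ is the projection to $B$ along the flow, $m$ is a cutoff, and both depend tamely on $f$. Up to a constant, the $k$-th Fourier coefficient of $w^+$ is
\[
\iint e^{i(\xi\cdot\Gamma(x,\theta)-k\theta)}\,m(x,\theta)\,\psi_j(\xi)\,\hat a(\xi)\,d\theta\,d\xi .
\]
For $k\leq0$ and $|\xi|\geq1$, Step~2 shows that the $\theta$-derivative of the phase is at least $c(|\xi|+|k|)$. For $|\xi|\leq1$, it is at least $|k|/2$ when $|k|$ is large. Since $|\hat a|\leq C\|a\|_0$, a fixed number of integrations by parts in $\theta$ gives
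\begin{equation}\label{e:basic}
\|(w^+)_{\leq0}\|_1\leq C\|m\|_d\|a\|_0 .
\end{equation}

The derivatives $\pl_x,\pl_\theta$ commute with the projection onto nonpositive modes. Applying $n$ of them to $w^+$ produces terms $m_\nu\cdot(\psi_j(D)\pl^\nu a)\circ\Gamma$ with $|\nu|\leq n$. The functions $m_\nu$ are supported in $\operatorname{supp}m$ and satisfy $\|m_\nu\|_d\leq C_n(1+\|f\|_{n-|\nu|+d'})$, with $d'$ independent of $n$. We apply \eqref{e:basic} to each term and use the interpolation inequalities for $C^n$ norms. This gives
\[\|(w^+)_{\leq0}\|_{n+1}\leq C_n(\|a\|_n+\|f\|_{n+d'}\|a\|_0),\]
and \eqref{e:gain} follows from Step~1.
\end{proof}

\subsection{Construction of the metrics: proof of Theorem \ref{th4}}
We use the following form of the Nash--Moser theorem \cite[Theorem III.1.1.3]{Ha}: a smooth tame map between tame Fr\'echet spaces whose derivative has a smooth tame family of right inverses has, locally, a smooth tame right inverse.

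By \eqref{e:gain}, the operators $R_f:C^0\to C^1$ are uniformly bounded. Interpolating with a fine $\iota$-invariant partition of unity, we find an operator $J$ of finite rank such that
\[\|(1-J)R_f\|_{C^0\to C^0}\leq1/4\qquad\text{for all }f\text{ near }0 .\]
We can take its range $\mc E$ to consist of smooth even functions that vanish near $\Sigma$. Put $m=\dim\mc E$. Choose an injective linear map $s\mapsto f_s$ from $\R^{m+1}$ to the smooth functions supported in $\{2\delta/3<x_3<3\delta/4\}$. Let $\chi\in C^\infty(N)$ be supported in $\{x_3<2\delta/3\}$ and equal to $1$ on $\{x_3\leq\delta/2\}$.

Let $\mc Y$ be the space of $\iota$-invariant vector fields on $SN$ that vanish on $\Sigma$. Let $\mc W$ be the space of $1$-forms $\eta$ with $\iota^*\eta=-\eta$ whose pull-back to $\Sigma$ is zero. Both spaces are tame: Seeley extension from $\Sigma$ and averaging under $\iota$ give tame projections onto them. For small $Y\in\mc Y$, let $\Phi_Y=\exp(Y)$, where $\exp$ is the exponential map of the Sasaki metric. This diffeomorphism commutes with $\iota$ and fixes $\Sigma$ pointwise. Near the origin we define the smooth tame map
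\begin{gather*}
P:\R^{m+1}\times C^\infty(N)\times\mc E\times\mc Y\to\R^{m+1}\times\mc W,\\
P(s,F,c,Y)=\big(s,\ \Phi_Y^*\alpha_f-(1+c)\alpha_0\big),\qquad f=f_s+\chi F .
\end{gather*}

We construct a right inverse of its derivative. Write $\Phi=\Phi_Y$. The variation $\dot Y$ is equivalent, by a smooth tame isomorphism, to the vector field $Q=\dot\Phi\circ\Phi^{-1}\in\mc Y$. The variation $\dot s$ is prescribed, and its contribution to the second component can be moved to the right-hand side. So, given $\eta\in\mc W$, we must solve
\begin{equation}\label{e:forms}
du+i_Qd\alpha_f+\chi\dot F\alpha_f=\Phi_*(\eta+\dot c\,\alpha_0),\qquad u=\alpha_f(Q).
\end{equation}
Evaluating on $X_f$ gives the scalar equation
\begin{equation}\label{e:scalar}
X_fu+\chi\dot F=y+T\dot c,\qquad y=(\Phi_*\eta)(X_f),\quad T\dot c=\big(\Phi_*(\dot c\,\alpha_0)\big)(X_f).
\end{equation}
The functions $y$ and $T\dot c$ are even. Near the origin, $T:\mc E\to C^0$ is close to the inclusion, so $\|(1-TJ)R_f\|_{C^0\to C^0}\leq1/2$. Hence the equation
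\[h-(1-TJ)R_fh=y\]
has a unique continuous even solution, and $\|h\|_0\leq2\|y\|_0$. By \eqref{e:gain} and induction on $n$, this solution is smooth and
\[
\|h\|_n\leq C_n\big(\|y\|_n+(\|f\|_{n+d}+\|Y\|_{n+d})\|y\|_0\big).
\]
These estimates and the resolvent identity show that $h$ depends continuously on $(f,Y,y)$. A tame inverse of a smooth tame family of linear maps is smooth tame \cite[Theorem II.3.1.1]{Ha}, so this dependence is smooth tame. By \eqref{e:linear}, equation \eqref{e:scalar} is solved by
\[u=u_fh,\qquad \dot F=F_fh,\qquad \dot c=-JR_fh .\]

Now put $Q=uX_f+Q'$, where $Q'\in\ker\alpha_f$ is determined by
\[i_{Q'}d\alpha_f=\Phi_*(\eta+\dot c\,\alpha_0)-\chi\dot F\alpha_f-du .\]
This is possible because, by \eqref{e:scalar}, the right side annihilates $X_f$. At points of $\Sigma$ it also annihilates $T\Sigma$, so it vanishes there. Hence $Q=0$ on $\Sigma$. The parities show that $Q$ is $\iota$-invariant. Thus $Q\in\mc Y$ solves \eqref{e:forms}, and we have a smooth tame family of right inverses.

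By the Nash--Moser theorem, there are continuous maps $F(s)$, $c(s)$, $Y(s)$, defined for small $s\in\R^{m+1}$ and vanishing at $s=0$, such that
\[
\Phi_{Y(s)}^*\alpha_{f(s)}=(1+c(s))\alpha_0,\qquad f(s)=f_s+\chi F(s).
\]
Since $\dim\mc E=m$, the Borsuk--Ulam theorem provides arbitrarily small $s\neq0$ with $c(s)=c(-s)$. Put $g_\pm=e^{2f(\pm s)}g_0$. These metrics agree near $K$. They differ on $\{2\delta/3<x_3<3\delta/4\}$, where $f(\pm s)=\pm f_s$. They are non-trapping on $M$, because non-trapping is an open condition.

The diffeomorphism $\Phi_{Y(-s)}\circ\Phi_{Y(s)}^{-1}$ pulls $\alpha_{f(-s)}$ back to $\alpha_{f(s)}$, so it conjugates the two geodesic flows. It fixes $\Sigma$ pointwise, and the two flows agree over $K$. Hence it is the identity over $K$. It therefore preserves $SM$ and fixes $\pl SM$, which shows that $(M,g_+)$ and $(M,g_-)$ have the same lens data.

Finally, an isometry between them that fixed $\pl M$ would be a conformal automorphism of a disk fixing its boundary. It would thus be the identity, contradicting $g_+\neq g_-$. \qed

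\end{document}
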